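\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}\def\ZZ{{\mathbb Z}}
\def\AA{{\mathbb A}}\def\PP{{\mathbb P}}\def\Gm{{\mathbb G}_m}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\E{{\mathcal E}}
\def\M{{\mathcal M}}\def\N{{\mathcal N}}\def\O{{\mathcal O}}
\def\T{{\mathcal T}}\def\W{{\mathcal W}}\def\Y{{\mathcal Y}}
\def\reg{{\mathrm{reg}}}\def\sing{{\mathrm{sing}}}\def\op{{\mathrm{op}}}
\def\gr{\operatorname{gr}}\def\ch{\operatorname{ch}}
\def\Spec{\operatorname{Spec}}\def\Proj{\operatorname{Proj}}
\def\quo{/\!/}\def\red{/\!/\!/}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{theorems}[lemmas]{Theorem}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definitions}[lemmas]{Definition}
\newtheorem{questions}[lemmas]{Question}
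\newtheorem{step}{Step}

\title[Differential operators on semisimple invariants]{Simplicity of rings of differential operators on invariants of semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rings of differential operators, Invariant theory, Canonical quantization}
\subjclass{Primary 16S32, 13A50, 53D55}

\begin{document}
\begin{abstract}
Let $R$ be the ring of invariants of a finite dimensional representation of a reductive group in characteristic zero. Levasseur and Stafford asked whether the ring of differential operators on $R$ is simple. We prove that it is whenever $R$ is $\QQ$-Gorenstein, and hence for every representation of every semisimple group. For an arbitrary reductive group, we prove that the ring of differential operators on half-forms is simple. Both results follow from the simplicity conjecture of Losev, Mason-Brown and Matvieievskyi, which we establish for all Hamiltonian reductions of cotangent representations.
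\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A smooth irreducible affine variety has a simple ring of differential operators. A singular one often does not, the cubic cone being the standard example \cite{BGG}. Rings of invariants have long been expected to behave in this respect as if they were smooth.

\begin{conjecture}\label{conLS}
Let $W$ be a finite dimensional representation of a reductive group $G$ over a field $k$ of characteristic zero, and let $R=k[W]^G$. Then $D_k(R)$ is a simple ring.
\end{conjecture}

This was posed as a question by Levasseur and Stafford \cite{LS}, who proved it for the classical rings of invariants; see also \cite{Sch}. It is known for finite groups \cite{Kan}, for tori \cite{MV}, and for certain representations of $\mathrm{SL}_2$ \cite{VdB}. Hsu recently proved simplicity for Braverman--Kazhdan spaces \cite{Hsu}. Smith and Van den Bergh \cite{SV} proved the analogue for linearly reductive groups in prime characteristic and proposed to deduce the conjecture by reduction modulo $p$. That approach meets a real obstacle: on several classical invariant rings, differential operators do not lift from characteristic $p$ \cite{JS}.

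We prove the conjecture for all semisimple groups, with no hypothesis on the representation.

\begin{theorem}\label{thA}
Conjecture \ref{conLS} holds whenever $R$ is $\QQ$-Gorenstein. In particular, it holds for every representation of every semisimple group.
\end{theorem}

The hypothesis disappears when functions are replaced by half-forms. Take $k=\CC$ and $X=\Spec R$. Let $D(X,\omega^{1/2})$ be the ring of global sections of the sheaf of twisted differential operators on $X^\reg$ whose class is half the canonical class.

\begin{theorem}\label{thB}
For every representation $W$ of every reductive group $G$, the ring $D(W\quo G,\omega^{1/2})$ is simple.
\end{theorem}

Both theorems come from a statement in symplectic geometry. A conical symplectic singularity has a \emph{canonical quantization}, and Losev, Mason-Brown and Matvieievskyi conjecture that this algebra is always simple \cite[Conjecture 5.14]{LMM}. The conjecture is known for covers of nilpotent orbits \cite{LMM,MM} and for quiver varieties of finite or affine type \cite[\S5.5]{LMM}. Our main theorem is the following.

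\begin{theorem}\label{thC}
Let $W$ be a representation of a reductive group $G$. Let $Y$ be the normalization of the closure of any symplectic leaf of the Hamiltonian reduction $T^*W\red G$. Then $Y$ is a conical symplectic singularity, and its canonical quantization is simple.
\end{theorem}

We do not assume that the moment map is flat. This matters for Theorem \ref{thA}, because invariant operators on $W$ need not account for all operators on $R$. The canonical quantization replaces the usual quantum Hamiltonian reduction. For the latter, simplicity is known at very generic parameters under flatness and freeness hypotheses \cite{Ti}. For the relation between $T^*W\red G$ and $T^*X^\reg$ when $W$ is large, see \cite{Sch,FL}.

Prime characteristic still plays a decisive part, but we lift no operators. Frobenius is applied only to the Hilbert series of a commutative ring, to show that its second coefficient is positive. The algebraic index theorem identifies this coefficient with the lowest weight of a module. Positive lowest weights are incompatible with finite dimensional representations, and an induction on $G$ does the rest.

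Section \ref{sec2} collects the facts we need about symplectic singularities and their quantizations. Section \ref{sec3} contains the Frobenius argument and its consequence for lowest weights. Theorem \ref{thC} is proved in Section \ref{sec4}. In Section \ref{sec5} we deduce Theorems \ref{thB} and \ref{thA} and indicate what the method does not reach.

\section{Generalities}\label{sec2}
The ground field is $\CC$ unless otherwise stated. Reductive groups may be disconnected.

\subsection{Symplectic singularities}\label{ss21}
A \emph{symplectic variety} is a normal variety $Y$ with a symplectic form $\omega$ on $Y^\reg$ that extends regularly to a resolution \cite{Be}. We use the following facts.
\begin{itemize}
\item[(S1)] $Y$ has rational Gorenstein singularities and finitely many symplectic leaves. For each morphism $g$ from a smooth variety to $Y$ there is a two-form $g^*\omega$, compatible with composition. On a leaf it is the symplectic form of the leaf \cite{Be,K1,Ke}.
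\item[(S2)] $Y$ is terminal if and only if $Y^\sing$ has codimension at least four \cite{N1}. Conversely, a normal variety with a symplectic form on its smooth locus is a symplectic variety if its singular locus has codimension at least four \cite{Fl}.
\item[(S3)] $Y$ has a \emph{terminalization}, that is, a projective birational morphism $\Y\to Y$ with $\Y$ $\QQ$-factorial, terminal, and symplectic for the pulled back form \cite{BCHM}.
\end{itemize}

We call $Y$ \emph{conical} if it is affine and $A=\CC[Y]=\bigoplus_{j\ge0}A_j$, with $A_0=\CC$ and Poisson bracket of degree $-\ell<0$. In that case $H^i(\Y^\reg,\O)=0$ for $i=1,2$, the group $H^2(\Y^\reg,\QQ)$ is spanned by classes of algebraic line bundles, and tori acting on $Y$ and rescaling $\omega$ act on $\Y$. See \cite[\S2]{L3} and \cite[Ch.~4]{LMM}.

A \emph{Hamiltonian action} $\nu$ on a conical $Y$ is an action of $\Gm$ preserving the bracket and the grading. We write $A^i$ for its weight spaces and put
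\[
Y^+=V(A^{<0}),\qquad Y^\nu=V(A^{\ne0})\subset\Spec A^0 .
\]
Passing to the limit along orbits gives a retraction $q:Y^+\to Y^\nu$. A closed set $S\subset Y$ is \emph{isotropic} if $g^*\omega=0$ whenever $g$ has image in $S$.

\begin{lemmas}\label{isotropy}
Let $\dim Y=2n$ and let $S\subset Y^\nu$ be isotropic. Then $\dim q^{-1}(S)\le n$. If $Y$ is terminal, then $\dim (q^{-1}(S)\cap Y^\sing)\le n-2$. If $\nu$ is non-trivial, then $A^{<0}\ne0$.
\end{lemmas}
\begin{proof}
Let $C\subset Y^+$ be smooth and locally closed. The action extends to a morphism $a:\AA^1\times C\to Y$ with $a(0,-)=q$. The form $a^*\omega$ is invariant under scaling of $\AA^1$, so it is pulled back from $\{0\}\times C$. Hence $\omega|_C=(q|_C)^*\omega$.

Thus $q^{-1}(S)$ meets each leaf in an isotropic subvariety, which gives both bounds. If $A^{<0}=0$, then $Y^+=Y$ and $\omega=q^*\omega$. This forces $Y^\nu=Y$.
\end{proof}

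\subsection{The canonical quantization}\label{ss22}
A \emph{quantization} of a Poisson variety is a sheaf of flat complete $\CC[[\hbar]]$-algebras that deforms $\O$, with commutator $\hbar\{\,,\}$ to first order. A quantization of a smooth symplectic variety or manifold has a \emph{period} in $H^2(-,\CC)[[\hbar]]$, namely its characteristic class minus $[\omega]/\hbar$. The period is compatible with restriction to open sets. It classifies quantizations when $H^1(\O)=H^2(\O)=0$ \cite{BK,NT}.

A graded quantization, with $\deg\hbar=\ell$, is \emph{even} if it has a graded anti-involution that sends $\hbar$ to $-\hbar$ and is the identity modulo $\hbar$. Under the same vanishing, a graded quantization is even if and only if its period is zero \cite[\S2.3]{L1}.

Let $Y$ be conical, with terminalization $\Y$. The quantization of $\Y^\reg$ with period zero pushes forward to a quantization $\O_\hbar$ of $\Y$. Let $\A_\hbar$ be the algebra of its $\Gm$-finite global sections. The \emph{canonical quantization} of $Y$ is
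\[
\A=\A_\hbar/(\hbar-1),\qquad \gr\A=A .
\]
It does not depend on $\Y$, and it is compatible with products. A Hamiltonian action lifts to $\O_\hbar$ and has a unique quantum moment map fixed by the anti-involution. We write $h\in\A$ for the image of this element, so that $[h,a]=ia$ for $a\in\A^i$. For all of this see \cite[\S3]{L3} and \cite[Chs.~4, 5]{LMM}.

For a finitely generated $\A$-module $\N$, let $V(\N)$ be the support of $\gr\N$ and let $\dim\N$ be its dimension. For a two-sided ideal $I$ we abbreviate $V(\A/I)$ to $V(I)$. This is a Poisson subvariety, and it is the support of an $\hbar$-flat quotient algebra of $\A_\hbar$. Rees modules naturally involve $\hbar^{1/\ell}$. Viewing them over $\A_\hbar$ merely multiplies the class of their reduction by $\ell$, and we suppress this.

A module is \emph{pure} if it has no non-zero submodule of smaller dimension. We need four results.
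\begin{itemize}
\item[(R1)] Since $A$ is Gorenstein, $\A$ and $\A[t]$ are Auslander--Gorenstein and Cohen--Macaulay, and pure modules have equidimensional support \cite{Bj}.
\item[(R2)] (Gabber's maximality principle \cite{BE}.) Let $Q$ be a module over one of these rings whose non-zero finitely generated submodules all have dimension $e$. Let $\M\subset Q$ be finitely generated. Among the finitely generated $\M'$ with $\M\subset\M'\subset Q$ and $\dim\M'/\M\le e-2$, there is a largest one.
\item[(R3)] If $\N$ is simple with annihilator $P$, then $V(P)$ is the closure of one leaf \cite{Gi}, and $2\dim\N\ge\dim V(P)$ \cite[Theorem 1.1]{L2}. The hypothesis on fundamental groups in \cite{L2} holds by \cite{N3}.
\item[(R4)] Suppose that a filtered algebra has a finitely generated commutative associated graded algebra with finitely many symplectic leaves. Then it has finitely many prime ideals \cite[Appendix]{ES}.
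\end{itemize}

\subsection{Slices}\label{ss23}
Let $Y$ be conical. Suppose that a terminalization factors as $\Y\xrightarrow{\rho}Y^\flat\to Y$, with $Y^\flat$ normal and birational to $Y$. We allow $Y^\flat=Y$.

\begin{definitions}
A point $y\in Y^\flat$ is \emph{good} if its analytic Poisson germ is isomorphic to $(\CC^{2k}\times Y_1,0)$. Here $Y_1$ is required to be conical, its vertex must be a leaf, and its canonical quantization $\A_1$ must be simple.
\end{definitions}

That slices of canonical quantizations are canonical is observed in \cite[\S5.5]{LMM}. We prove the form of this fact that we use.

\begin{propositions}\label{slice}
Let $\Sigma\subset Y^\flat$ be a leaf that is not open and consists of good points.
\begin{enumerate}
\item If $Y^\flat=Y$, then $\overline\Sigma$ is not a component of $V(I)$ for any ideal $I\subset\A$.
\item If $Z\subset\Y$ is the support of an $\hbar$-flat quotient algebra of $\O_\hbar$, then no component of $Z$ has image $\overline\Sigma$.
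\end{enumerate}
\end{propositions}
\begin{proof}
Take $y\in\Sigma$. Identify a neighborhood of $y$ with a small ball $B$ about the vertex of $Y_2=\CC^{2k}\times Y_1$. Put $\Y_B=\rho^{-1}(B)$, and let $\Y_2$ be a terminalization of $Y_2$.

Both $\Y_B$ and $\Y_2|_B$ extract exactly the crepant divisors over $B$, so they are isomorphic in codimension one. Their smooth loci have $H^1(\O)=H^2(\O)=0$, by (S1) and (S2), because $B$ is Stein. By the exponential sequence and the conical structure, line bundles on $\Y_2^\reg|_B$ are therefore classified by $H^2(\Y_2^\reg,\ZZ)$. Hence the transform of some power of a $\rho$-ample bundle is the restriction of an algebraic line bundle. The $\Proj$ of its section algebra is a crepant terminal model $\Y_2'\to Y_2$ that restricts to $\Y_B$.

Now $\Y_B^\reg$ carries two quantizations of period zero. One is $\O_\hbar$, and the other comes from a terminalization of $Y_2$ dominating $\Y_2'$. They are isomorphic. Writing $\mathbf W_\hbar$ for the Weyl algebra of $\CC^{2k}$, we obtain a homomorphism
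\[
\mathbf W_\hbar\otimes_{\CC[\hbar]}\A_{1,\hbar}\longrightarrow\Gamma(\Y_B,\O_\hbar^{\mathrm{an}})
\]
that lifts the identification of germs. The target maps to the completion of $\O_\hbar$ at any point over $y$. When $Y^\flat=Y$, it also maps to the completion of $\A_\hbar$ at $y$.

Suppose that (1) or (2) fails. Let $\B$ be the completion of the $\hbar$-flat quotient in question at a general point of the offending component. In case (2), this component is the closure of a leaf of $\Y$, whose form is pulled back from $\Sigma$ by (S1). So it is generically \'etale over $\Sigma$. In either case, then, $\B/\hbar\B$ is finite over the formal neighborhood of $0$ in $\CC^{2k}$.

The standard splitting of a Weyl factor \cite[Appendix]{ES} gives $\B=\mathbf W_\hbar^\wedge\mathbin{\hat\otimes}\B_1$. Here the centralizer $\B_1$ of $\mathbf W_\hbar$ is non-zero and free of finite rank over $\CC[[\hbar]]$. The algebra $\A_{1,\hbar}$ maps to $\B_1$. So $\A_1\otimes K$ has a non-zero finite dimensional module over $K=\CC((\hbar^{1/\ell}))$. But $\A_1$ is simple with center $\CC$, and it is infinite dimensional because $\Sigma$ is not open. This is a contradiction.
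\end{proof}

\subsection{The twistor cone}\label{ss24}
The next construction trades a line bundle on $\Y$ for a Hamiltonian action on a terminal cone. It is the affinization of Kaledin's twistor deformation \cite{K2}, which Namikawa extended to terminal varieties \cite{N2}.

Suppose that the terminalization $\Y\to Y$ is not an isomorphism, and let $L$ be ample on $\Y$. The cited papers provide a graded Poisson deformation $\Y_{\AA^1}\to\AA^1=\Spec\CC[t]$ of $\Y$ with the following properties.
\begin{itemize}
\item The variety $\Y_{\AA^1}$ is terminal and projective over its affinization $Y_{\AA^1}$, and $L$ extends to an ample bundle on it.
\item The morphism $\Y_{\AA^1}\to Y_{\AA^1}$ is an isomorphism away from $Y^\sing\times\{0\}$.
\item The $\Gm$-torsor $\T$ of $L$ has an invariant symplectic form on its smooth locus, with moment map $t$. Its Hamiltonian reduction at $t=0$ is $\Y$.
\end{itemize}
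The deformation is equivariant for tori of graded Poisson automorphisms of $Y$ \cite[Ch.~4]{LMM}. After replacing $L$ by a power and averaging a primitive of the form, so is $\T$.

Put $\hat A=\bigoplus_{i\in\ZZ}H^0(\Y_{\AA^1},L^i)$ and $\hat Y=\Spec\hat A$. Let $\nu_L$ be the action that defines this $\ZZ$-grading.

\begin{propositions}\label{twistor}
The variety $\hat Y$ is a terminal conical symplectic variety of dimension $\dim Y+2$, and $\T=\hat Y\setminus V(\hat A^{>0})$. Let $\hat\A$ be its canonical quantization. Then the quantum Hamiltonian reduction of $\hat\A_\hbar|_\T$ at $h_L=0$ is $\O_\hbar$. In particular, there is a homomorphism $\hat\A^0\to\A$ that kills $h_L$.
\end{propositions}
\begin{proof}
The ring $\hat A$ is normal, and it is finitely generated by \cite{BCHM}. Since $L$ is ample, $\T$ is the stated open set. Its complement has codimension at least two because $\hat A=\CC[\T]$. So $\hat Y^\reg$ is symplectic, and $\hat A$ is a Poisson algebra.

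The singular locus of $\T$ has codimension at least four. Let $C$ be a component of $\hat Y^\sing$ that misses $\T$. Then $C$ lies over $Y^\sing\times\{0\}$, so its ideal contains $t$. This ideal is Poisson, and $\{t,f\}=if$ for $f\in\hat A^i$. Hence it contains $\hat A^{\ne0}$. Thus $C$ embeds in $Y^\sing$, and $\dim C\le\dim\hat Y-4$. By (S2), $\hat Y$ is symplectic and terminal.

The ring $\hat A$ has a second grading $j$, lifted from $Y$, which is positive on $\hat A^0$. Take homogeneous generators $f,f'$ of bidegrees $(i,j)$ and $(i',j')$, with $i>0>i'$. The element $f^{-i'}f'^{\,i}\in\hat A^0$ is not constant, since no power of $L$ is trivial. Hence $j/i>j'/i'$. Choose a rational number $a$ separating the two finite sets of ratios. A multiple of $j-ai$ is then a conical grading.

Finally, the reduction of an even quantization at the invariant moment map is an even graded quantization of $\Y$. Its period is zero, so it is $\O_\hbar$.
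\end{proof}

\section{The behavior of Hilbert series under Frobenius}\label{sec3}
Throughout this section, $Y$ is a \emph{terminal} conical symplectic variety and $\nu$ is a non-trivial Hamiltonian action. In \S\S\ref{ss31}--\ref{ss33} we put $\dim Y=2n$.

\subsection{Two coefficients}\label{ss31}
Fix a closed isotropic cone $S\subset Y^\nu$. Put $m=\dim S$ and $r=n-m$. Let $\mathcal C$ be the category of finitely generated bigraded $A$-modules $N=\bigoplus N^k_j$ supported on $q^{-1}(S)$. For such a module, $N^k=0$ when $k\ll0$, and each $N^k$ is a finitely generated $A^0$-module of dimension at most $m$. Put
\[
\chi_N(u,\epsilon)=\sum_{k,j}\dim N^k_j\,e^{-ku-j\epsilon},
\qquad
\Phi_N(u)=\lim_{\epsilon\to0}\epsilon^m\chi_N(u,\epsilon).
\]
Thus $\Phi_N$ is the generating function of the $m$-dimensional multiplicities of the $N^k$.

The series $\chi_N$ can be written with a denominator that is a product of factors $1-e^{-iu-j\epsilon}$, at most $m$ of which have $i=0$. Expand it as $\sum_{l\le n}\chi_{N,l}$, with $\chi_{N,l}$ homogeneous of degree $-l$ in $(u,\epsilon)$. Then each $\epsilon^m\chi_{N,l}$ is regular along $\epsilon=0$, and
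\[
\Phi_N(u)=c(N)u^{-r}+c'(N)u^{1-r}+\cdots .
\]
The two displayed terms are the limits of $\epsilon^m\chi_{N,n}$ and $\epsilon^m\chi_{N,n-1}$.

Suppose that $N=A/\mathfrak q$ is a domain. If $q(V(\mathfrak q))$ has dimension less than $m$, then $\Phi_N=0$. Otherwise $\Phi_N$ has a pole of order exactly $\dim N-m$, with positive leading coefficient. Prime filtrations now give the following properties.
\begin{itemize}
\item[(i)] The numbers $c$ and $c'$ are rational and additive. Raising all $\nu$-weights by $w$ replaces $c'$ by $c'-wc$. Shifting the degree $j$ has no effect.
\item[(ii)] One has $c(N)\ge0$, with strict inequality exactly when the support has an $n$-dimensional component whose image in $S$ has dimension $m$. If $c(N)=0$, then $c'(N)\ge0$.
\item[(iii)] If $\dim N\le n-1$, then $c'(N)$ is a linear function of the lengths of $N$ at the primes of dimension $n-1$.
\end{itemize}
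By (iii) and Lemma \ref{isotropy}, both $c$ and $c'$ vanish on modules in $\mathcal C$ that are supported in $Y^\sing$.

\subsection{Positivity}\label{ss32}
These definitions also make sense after a general reduction to a finite field of characteristic $p$. Such a reduction preserves the bounds of Lemma \ref{isotropy} and the $\nu$-invariant volume form $\omega^n$ on $Y^\reg$. Let $F$ be the Frobenius morphism.

\begin{lemmas}\label{frob}
In characteristic $p$, every $N\in\mathcal C$ satisfies
\[
c(F^*N)=p^nc(N),\qquad c'(F^*N)=p^{n+1}c'(N).
\]
\end{lemmas}
\begin{proof}
Let $E=F_*A$, graded by $\frac1p\ZZ^2$. Since $F_*F^*N=N\otimes E$, we have $\Phi_{N\otimes E}(u)=p^m\Phi_{F^*N}(u/p)$. So it suffices to prove that tensoring with $E$ multiplies both $c$ and $c'$ by $p^{2n}$.

On $Y^\reg$, the module $E$ is locally free of rank $p^{2n}$. By duality for $F$, the volume form identifies $E$ with $E^\vee$ there, preserving $\nu$-weights. Since the singular locus contributes nothing, the assertion is additive in $N$. We may thus assume that $N=A/\mathfrak q$. The assertion for $c$ is clear, and so is the assertion for $c'$ when $\dim N<n$.

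Let $\dim N=n$. Choose a map $E_0\to E$ from a free bigraded module that is an isomorphism at $\mathfrak q$. Over $Y^\reg$, the induced maps
\[
N\otimes E_0\to N\otimes E,\qquad N\otimes E^\vee\to N\otimes E_0^\vee
\]
are injective. Call their cokernels $Q_1$ and $Q_2$. At a prime of dimension $n-1$, the two maps are given by transposed square matrices over a one-dimensional local domain. Both cokernels therefore have length equal to the order of the determinant. By (iii), $c'(Q_1)=c'(Q_2)$. Hence
\[
2c'(N\otimes E)=c'(N\otimes E_0)+c'(N\otimes E_0^\vee)=2p^{2n}c'(N),
\]
because the weights of $E_0$ and $E_0^\vee$ are opposite.
\end{proof}

\begin{propositions}\label{positive}
Let $N=A/J$ belong to $\mathcal C$, with its generator in weight zero. If $c(N)>0$, then $c'(N)>0$.
\end{propositions}
\begin{proof}
Reduce to characteristic $p$, preserving the Hilbert series of $N$. Let $\mathfrak a\subset A$ be generated by $A^{<0}$ and by the ideal of $S$ in $A^0$. Then $V(\mathfrak a)=q^{-1}(S)$, and $\mathfrak a$ has generators of non-positive weight.

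Fix a prime filtration of $A/\mathfrak a$. It induces a filtration on every bigraded quotient $Q$ of $A/\mathfrak a$. Each factor of the induced filtration either equals one of the finitely many original factors or has $c=0$. By (ii), there is a constant $C\ge0$, independent of $Q$, such that $c'(Q)\ge-Cc(Q)$.

Let $N'=A/J'\in\mathcal C$ be any cyclic module generated in weight zero. Some power of $\mathfrak a$ kills $N'$. So $N'$ has a finite filtration whose factors are quotients of $A/\mathfrak a$ generated in non-positive weights. By (i), $c'(N')\ge-Cc(N')$.

Apply this to $F^{e*}N'=A/J'^{[p^e]}$. Lemma \ref{frob} gives $p^ec'(N')\ge-Cc(N')$ for all $e$. Therefore
\begin{equation}\label{nonneg}
c'(N')\ge0 .
\end{equation}

To obtain strict inequality, choose a bihomogeneous $f\ne0$ of weight $w<0$, using Lemma \ref{isotropy}. Put $N_e=F^{e*}N$. By Krull's intersection theorem, for $e\gg0$ the element $f$ is non-zero in $N_e$ at the generic point of each component of the support. Thus $c(fN_e)>0$. Both $fN_e$ and $N_e/fN_e$ are cyclic, generated in weights $w$ and $0$ respectively. By \eqref{nonneg} and (i),
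\[
p^{e(n+1)}c'(N)=c'(fN_e)+c'(N_e/fN_e)\ge|w|\,c(fN_e)>0 .\qedhere
\]
\end{proof}

\subsection{The index theorem}\label{ss33}
We return to characteristic zero. Let $M$ be a complex symplectic manifold of dimension $2e$, with a quantization of characteristic class $\theta$. Consider a coherent $\hbar$-flat module, supported on $\Lambda$, whose reduction modulo $\hbar$ is $N$. Bressler, Nest and Tsygan \cite{BNT} show that the trace density carries the Chern character of this module to
\[
\ch(N)\,\hat A(M)\,e^\theta\in H^*_\Lambda(M,\CC((\hbar))).
\]
The Chern character comes from negative cyclic homology, which the trace density sends into degrees at most $2e$. So the class above vanishes in degrees greater than $2e$. When $\dim\Lambda=e$, this gives
\begin{equation}\label{BNT}
\ch_{e+1}(N)=-\theta_0\ch_e(N)\quad\text{in }H^{2e+2}_\Lambda(M,\CC),
\end{equation}
where $\theta_0$ is the constant term of $\theta$. For smooth supports, consequences of this kind are studied in \cite{Ba}.

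\begin{propositions}\label{weight}
Let $\N=\A v$, with $hv=\mu v$. Let $\Lambda$ be a non-empty union of $n$-dimensional components of $V(\N)$ that meets the other components in dimension at most $n-2$. Suppose that $\Lambda\subset q^{-1}(S)$ for some isotropic $S\subset Y^\nu$. Then $\mu$ is a positive rational number.
\end{propositions}
\begin{proof}
Replace $S$ by $q(\Lambda)=\Lambda\cap Y^\nu$. Grade $\N$ so that $h$ acts on $\N^k$ by $\mu+k$, and filter it by the subspaces $\A_{\le j}v$. Let $N$ be the quotient of $\gr\N$ by the sections supported on the other components. This is a cyclic module in $\mathcal C$, with support $\Lambda$ and with $c(N)>0$. By Proposition \ref{positive}, it suffices to show that $c'(N)=\mu c(N)$.

Let $T$ be the product of $\nu$ and the contracting $\Gm$, with equivariant parameters $u$ and $\epsilon$. Write $\tau^T=\tau^T_n+\tau^T_{n-1}+\cdots$ for the equivariant Riemann--Roch class of $N$ in the Borel--Moore homology of $\Lambda$ \cite{EG}. Define $\tau^\nu$ similarly. We claim that
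\begin{equation}\label{tau}
\tau^\nu_{n-1}=\mu u\,\tau^\nu_n .
\end{equation}

Let $Y^\circ$ be $Y^\reg$ with the other components of $V(\N)$ removed. The set $\Lambda\setminus Y^\circ$ has dimension at most $n-2$. So it is enough to prove \eqref{tau} on $\Lambda^\circ=\Lambda\cap Y^\circ$.

For large $b$, form the smooth symplectic variety
\[
M=\bigl(Y^\circ\times T^*(\CC^b\setminus0)\bigr)\red\Gm .
\]
The module $\N\boxtimes\O$ descends to a quantum Hamiltonian reduction on $M$, at a parameter $\lambda$ that is an affine function of $\mu$. Its support is $\Lambda^\circ\times_{\Gm}(\CC^b\setminus0)$, which approximates the Borel construction of $\Lambda^\circ$. The quantization being reduced is even. By the quantum Duistermaat--Heckman theorem \cite[Theorem 5.4.1]{L1}, the period of the reduction is a universal multiple of $\lambda u$.

Now apply \eqref{BNT}. Since $c_1(M)=0$, and since the Todd class of $\PP^{b-1}$ accounts for the passage to equivariant classes, we obtain
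\[
\tau^\nu_{n-1}=(\kappa\mu+\kappa')\,u\,\tau^\nu_n .
\]
The constants $\kappa$ and $\kappa'$ depend at most on $b$, and the argument applies to any indexing of the weight spaces. To evaluate the constants, take the module $\CC[x]$ over the Weyl algebra, with $h=x\partial+\frac12$, and place $1$ in weight $w$. Then $\mu=\frac12-w$ and $\tau^\nu=e^{-wu}u(1-e^{-u})^{-1}[\Lambda]$. So $\kappa=1$ and $\kappa'=0$, which proves \eqref{tau}.

By the Gysin sequence for $\Gm\subset T$, equation \eqref{tau} implies that
\[
\tau^T_{n-1}=\mu u\,\tau^T_n+\epsilon\sum_i a_i[\Lambda_i],
\]
where the $\Lambda_i$ are the components of $\Lambda$ and $a_i\in\CC$. Push forward to a $T$-representation containing $Y$, and divide by the product of its weights. By Riemann--Roch, this gives
\[
\chi_{N,n-1}=\mu u\,\chi_{N,n}+\epsilon\sum_ia_i\,\chi_{\CC[\Lambda_i],n}.
\]
Multiply by $\epsilon^m$ and let $\epsilon\to0$. The last sum drops out, leaving $c'(N)=\mu c(N)$.
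\end{proof}

\subsection{Lowest weights}\label{ss34}
Proposition \ref{weight} says nothing about modules of small dimension, and these are the ones we wish to exclude. We reach them by degenerating the diagonal bimodule. The use of (R2) below is modelled on its use for nearby cycles of $D$-modules.

\begin{theorems}\label{lowest}
Let $v\ne0$ be a vector in an $\A$-module, with $\A^{<0}v=0$ and $hv=\mu v$. Then $\mu$ is a positive rational number. Consequently, there is no non-zero $\A$-module on which $h$ is diagonalizable with finitely many eigenvalues.
\end{theorems}
\begin{proof}
The second statement follows from the first, applied to $\nu$ and to $\nu^{-1}$.

Put $\dim Y=2d$. The algebra $\E=\A\otimes\A^\op$ is the canonical quantization of the terminal variety $Y\times\bar Y$, where $\bar Y$ carries the form $-\omega$. Call an $\E$-module \emph{small} if its dimension is less than $2d$.

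Let $\E[t]$ act on $Q=\A[t^{\pm1}]$ by $(a\otimes b)\cdot x=t^j\,axb$ for $b\in\A^j$. Set
\[
\M=\E[t]\cdot1=\bigoplus_i\A\A^{\le i}\,t^i,\qquad \N=\M/t\M .
\]
Define an operator $s$ on $Q$ by $s(xt^i)=x(h+i)t^i$ for $x\in\A$. It commutes with $\E$, satisfies $st=t(s+1)$, and preserves every submodule graded by powers of $t$.

The degree zero part of $\N$ is $\A/\A\A^{<0}$, on which $s$ is right multiplication by $h$. So any polynomial $\beta$ with $\beta(s)\N=0$ satisfies $\beta(h)\in\A\A^{<0}$, and hence $\beta(\mu)=0$. We shall find such a polynomial whose roots are positive and rational.

\setcounter{step}{0}
\begin{step}
\emph{The operator $s$ is algebraic on $\N$.}

Let $C=\A^0/(\A^0\cap\A\A^{<0})$. The spectrum of $\gr C$ is a Poisson subvariety of $Y^\nu$. The variety $Y^\nu$ has finitely many leaves, namely the components of the fixed loci in the leaves of $Y$. By (R4), $C$ has finitely many maximal ideals. So the central element $h-\lambda$ is a unit in $C$ for all but finitely many $\lambda\in\CC$. Since $C$ has countable dimension, $h$ is algebraic in $C$. The claim follows because $1$ generates $\N$.
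\end{step}

\begin{step}
\emph{One has $\dim\N\le2d$. If $\N/(s-\lambda)\N$ is not small, then $\lambda\in\QQ_{>0}$.}

Use the action $(\nu,\nu^{-1})$ on $Y\times\bar Y$. Its quantum moment map is $H=h\otimes1+1\otimes h$. The generator of $\N$ is killed by $\A^{<0}\otimes1$, by $1\otimes\A^{>0}$, and by $a\otimes1-1\otimes a$ for $a\in\A^0$. Hence $V(\N)\subset q^{-1}(S)$, where $S$ is the diagonal of $Y^\nu\times Y^\nu$. This set is isotropic, so $\dim\N\le2d$ by Lemma \ref{isotropy}.

Divide $\N/(s-\lambda)\N$ by its largest small submodule. The quotient is non-zero and pure, so its support has pure dimension $2d$ by (R1). On its generator, $H$ acts by $2\lambda$. Proposition \ref{weight} gives $2\lambda\in\QQ_{>0}$.
\end{step}

\begin{step}
\emph{Conclusion.}

Every non-zero finitely generated submodule of $Q$ has dimension $2d+1$. Indeed, it lies in $\A[t^{\pm1}]$ and contains a copy of $\A[t]$. By (R2), there is a largest finitely generated $\M'\supset\M$ in $Q$ with $\dim\M'/\M\le2d-1$. By uniqueness it is graded, and so it is stable under $s$.

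The module $\N'=\M'/t\M'$ has no non-zero small submodule. For if $K/t\M'$ were one, then $t^{-1}K$ would contradict the maximality of $\M'$. Moreover, the natural map $\N\to\N'$ has small kernel and small cokernel.

It follows from Step 1 that $s$ is algebraic on $\N'$. Each non-zero generalized eigenspace of $s$ on $\N'$ has dimension $2d$. So the corresponding generalized eigenspace of $\N$ is not small, and the eigenvalue lies in $\QQ_{>0}$ by Step 2.

Since $st=t(s+1)$, the operator $s$ is algebraic on every $\M'/t^k\M'$, with eigenvalues in $\QQ_{>0}$. For large $k$ we have $t^k\M'\subset t\M$, and then $\N$ is a subquotient of $\M'/t^k\M'$.\qedhere
\end{step}
\end{proof}

\section{Hamiltonian reductions}\label{sec4}
\subsection{Higgs cones}\label{ss41}
A symplectic representation $M$ of a reductive group $G$ has \emph{cotangent type} if $M=W\oplus W^*$, with $W$ and $W^*$ invariant and Lagrangian. Equivalently, each irreducible summand of symplectic type has even multiplicity. Let $M\red G$ be the reduced quotient by $G$ of the zero fiber of the moment map. We recall its structure; see \cite[\S2.3]{L2}, \cite{Ma} and \cite{Lu}.
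\begin{itemize}
\item[(H1)] The leaves of $M\red G$ are the connected components of the loci on which the stabilizer of the closed orbit has a fixed conjugacy class. The form on a leaf pulls back to $\omega_M$ on the union of the closed orbits over it.
\item[(H2)] Let $Gx$ be a closed orbit in the zero fiber, with stabilizer $K$, and put $M_1=(\mathfrak gx)^\perp/\mathfrak gx$. Near the image of $x$, the variety $M\red G$ is analytically Poisson isomorphic to $M_1\red K$ near $0$. The same holds for the projective quotient defined by a character of $G$.
\item[(H3)] Let $\Sigma$ be a leaf with stabilizer $K$. The map $M^K\red(N_G(K)/K)\to M\red G$ is finite. It identifies $\Sigma$ with a leaf that has trivial stabilizer.
\end{itemize}
As $K$-modules, $M\cong M_1\oplus\mathfrak g/\mathfrak k\oplus(\mathfrak g/\mathfrak k)^*$. So if $M$ has cotangent type, then so does $M_1$.

\begin{definitions}
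A \emph{Higgs cone for $G$} is the normalization of the closure of a leaf of $M\red G$, where $M$ has cotangent type.
\end{definitions}

The following lemma addresses a point raised in \cite[\S1.4]{L2}. For large representations, see \cite{HSS}.

\begin{lemmas}\label{higgssymp}
A Higgs cone $Y$ is a conical symplectic variety.
\end{lemmas}
\begin{proof}
Let $\Sigma$ be the leaf, and let $\tilde Y\to Y$ be a resolution. Take the union of the closed orbits over a small dense open subset of $\Sigma$, and let $\tilde N$ be its closure in $M\times\tilde Y$. This set is closed and $G$-stable, so its image in $(M\quo G)\times\tilde Y$ is closed. Hence $\tilde N\to\tilde Y$ is surjective.

By (H1), the pullback of $\omega_\Sigma$ to a resolution of $\tilde N$ is the pullback of $\omega_M$, so it is regular. A rational form is regular if it becomes so under a surjective morphism of smooth varieties. Thus $\omega_\Sigma$ is regular on $\tilde Y$.

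The Poisson bracket extends to the normalization \cite{K1}. On $Y^\reg$, the bracket and the form are regular and mutually inverse, so the form is symplectic there. Scaling of $M$ supplies the conical grading.
\end{proof}

Every Higgs cone is the product of $M^G$ with a Higgs cone for a representation without fixed vectors. The vertex of the latter is a leaf, because that representation has no invariants of degree one.

Order reductive groups lexicographically by dimension and then by number of components. Call a point of a variety \emph{$G$-small} if its analytic Poisson germ is that of the vertex of a Higgs cone for a group smaller than $G$.

\begin{lemmas}\label{dichotomy}
Let $Y$ be a Higgs cone for $G$ of positive dimension, with $M^G=0$. Then every point of $Y$ other than the vertex is $G$-small. Moreover, at least one of the following holds.
\begin{itemize}
\item[(a)] $Y$ has a non-trivial Hamiltonian action.
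\item[(b)] There is a projective birational morphism $Y^\flat\to Y$ of symplectic varieties, preserving the forms, such that every point of $Y^\flat$ is $G$-small.
\end{itemize}
\end{lemmas}
\begin{proof}
A non-zero vector has a proper stabilizer $K$. Under (H2), each analytic branch of a leaf closure becomes the germ of a leaf closure in $M_1\red K$. This proves the first statement.

Let $\Gm$ act on $M=W\oplus W^*$ with weights $1$ and $-1$. If it acts non-trivially on the leaf $\Sigma$ that defines $Y$, then (a) holds.

Suppose that it acts trivially. Its moment map is then constant on $\Sigma$, and hence zero by homogeneity. So $\overline\Sigma$ embeds as a leaf closure in $M\red\tilde G$, where $\tilde G=G\times\Gm$. The stabilizer $K\subset\tilde G$ of this leaf surjects onto $\Gm$. Therefore $G'=N_{\tilde G}(K)/K$ is a subquotient of $G$.

By (H3), $Y$ is a Higgs cone for the action of $G'$ on $M^K=W^K\oplus(W^*)^K$, attached to a leaf with trivial stabilizer. The image of $\Gm$ in $G'$ acts on $W^K\ne0$ by scalars. So the character $\theta=\det W^K$ of $G'$ has infinite order.

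The $\theta$-quotient is projective over $M^K\red G'$. It is an isomorphism over the leaf, because closed orbits with trivial stabilizer are $\theta$-stable. Let $Y^\flat$ be the normalization of the closure of the leaf in this quotient. The character $\theta$ has finite order on the stabilizer of any semistable point, so such stabilizers are proper subgroups of $G'$. Now (H2) and Lemma \ref{higgssymp} give (b).
\end{proof}

\subsection{Simplicity of the canonical quantization}\label{ss42}
Together with Lemma \ref{higgssymp}, the next theorem is Theorem \ref{thC}.

\begin{theorems}\label{main}
The canonical quantization $\A$ of a Higgs cone $Y$ is simple.
\end{theorems}
\begin{proof}
We use induction on $G$. Thus $G$-small points are good in the sense of \S\ref{ss23}. A Weyl factor does not affect simplicity, so we may assume that $M^G=0$ and $\dim Y>0$. Suppose that $I$ is a non-zero proper ideal of $\A$.

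\setcounter{step}{0}
\begin{step}
\emph{The algebra $\A/I$ is finite dimensional.}

The variety $V(I)$ is a union of closures of leaves that are not open. By Lemma \ref{dichotomy} and Proposition \ref{slice}(1), it consists of the vertex alone.
\end{step}

In case (a) of Lemma \ref{dichotomy}, put $Y^\flat=Y$. In either case, choose a terminalization $\Y$ of $Y^\flat$. It is also a terminalization of $Y$.

Suppose first that $\Y=Y$. In case (a), the module $\A/I$ contradicts Theorem \ref{lowest}. In case (b), the vertex is good, which contradicts Proposition \ref{slice}(1). So $\Y\ne Y$, and we may form the twistor cone $\hat Y$. Put $\dim\hat Y=2n$, so that $n\ge2$.

By Proposition \ref{twistor}, $\A/I$ is a module over $\hat\A^0$ on which $h_L$ acts by zero. Let $\W^0$ be a simple submodule. Let $\W$ be the simple quotient of $\hat\A\otimes_{\hat\A^0}\W^0$ that has $\W^0$ as its zero weight space. Each $\hat\A^i$ is finite over $\hat\A^0$, so all weight spaces $\W^i$ are finite dimensional. Let $P$ be the annihilator of $\W$.

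\begin{step}
\emph{The ideal $P$ is not zero.}

Since $\W^0$ is finite dimensional and generates $\W$, the support $V(\W)$ lies over the vertex of $\Spec\hat A^0$. That fiber is $\Lambda^+\cup\Lambda^-$, where $\Lambda^\pm$ is the set $q^{-1}(0)$ for the action $\nu_L^{\pm1}$. These two sets meet only in the vertex, and each has dimension at most $n$.

If $P=0$, then $V(\W)$ has pure dimension $n$, by (R3) and (R1). Its components in one of $\Lambda^+$, $\Lambda^-$ then satisfy the hypotheses of Proposition \ref{weight}, with $\mu=0$. This is impossible.
\end{step}

\begin{step}
\emph{The variety $V(P)$ meets $\T$.}

Otherwise $\hat A^{>0}$ is nilpotent modulo $\gr P$, so $\W^i=0$ for $i\gg0$. Then $\W$ has a highest weight vector of non-negative weight. This contradicts Theorem \ref{lowest} for $\nu_L^{-1}$.
\end{step}

\begin{step}
\emph{Case (b) does not occur, and in case (a) the variety $V(P)$ is a surface.}

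The associated primes of $\gr P$ are Poisson, and a Poisson prime containing $t$ contains $\hat A^{\ne0}$. Hence $t$ is a non-zero-divisor on $\hat A/\gr P$ over $\T$. Hamiltonian reduction of $\hat\A/P$ therefore yields an $\hbar$-flat quotient algebra of $\O_\hbar$. Its support is
\[
Z=\bigl(V(P)\cap\T\cap\{t=0\}\bigr)/\Gm\subset\Y .
\]
The image of $V(P)\cap\T$ in $\Y_{\AA^1}$ is closed and stable under the contracting action. It is non-empty by Step 3, so it meets $\{t=0\}$. Thus $Z\ne\emptyset$. By Step 2,
\[
\dim Z=\dim V(P)-2<\dim Y .
\]

Each component of $Z$ is the closure of a leaf, and maps generically finitely onto the closure of a leaf of $Y^\flat$ that is not open. In case (b), all points of $Y^\flat$ are good, and this contradicts Proposition \ref{slice}(2). In case (a), the same proposition shows that $Z$ maps to the vertex. So $Z$ is finite, and $\dim V(P)=2$.
\end{step}

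\begin{step}
\emph{Case (a) does not occur.}

Let $\nu$ be a non-trivial Hamiltonian action on $Y$, and lift it to $\hat Y$. The lift preserves $P$, being inner. So it fixes a point $z$ of the finite set $Z$. After changing the lift by a power of $\nu_L$, we may assume that it acts trivially on the fiber $\T_z$. The lift $\hat\nu$ is still non-trivial.

By (R3), $V(P)$ is the closure of a single two-dimensional leaf. This leaf contains the curve $\T_z$, since no point of $\T$ is a leaf. A symplectic action of $\Gm$ on a connected surface that fixes a curve is trivial, as one sees from the tangent weights. So $\hat\nu$ acts trivially on $V(P)$.

It follows that $\hat\A/P$ has only finitely many $\hat\nu$-weights. The quantum moment map of $\hat\nu$ preserves the finite dimensional space $\W^0$, so it has an eigenvector there. This vector generates $\W$. Hence the moment map is diagonalizable on $\W$ with finitely many eigenvalues, which contradicts Theorem \ref{lowest}.\qedhere
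\end{step}
\end{proof}

\section{Rings of differential operators}\label{sec5}
\subsection{Simplicity}\label{ss51}
Let $R=\CC[W]^G$, $X=\Spec R$ and $U=X^\reg$. Since $R$ is normal, $D(R)=\Gamma(U,\mathcal D_U)$.

\begin{propositions}\label{embed}
There is a Higgs cone $Y$ for $G$ whose canonical quantization $\A$ admits a homomorphism to $D(X,\omega^{1/2})$ with image containing $R$.
\end{propositions}
\begin{proof}
Invariant differential operators on $W$ act on $R$. Taking symbols gives a Poisson homomorphism $\CC[T^*W]^G\to\CC[T^*U]$. By reductivity it kills the invariants in the ideal of the moment map. We thus have a Poisson morphism $T^*U\to T^*W\red G$. The closure of its image is the closure of a leaf. Let $Y$ be the corresponding Higgs cone.

Choose $0\ne f\in R$ such that $X_f$ and the morphism $W_f\to X_f$ are smooth. Every vector field on $X_f$ lifts to an invariant vector field on $W_f$. Hence the induced morphism $T^*U\to Y$ is birational. It preserves the symplectic forms, and it is equivariant for the torus $\Gm^2$ that scales $W$ and $W^*$.

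We next embed $T^*U$ in a terminalization of $Y$. Choose a smooth variety containing $T^*U$ as a dense open set and projective over $Y$. Its canonical divisor is the zero divisor $E$ of the top power of $\omega$. This divisor is effective, exceptional over $Y$, and disjoint from $T^*U$. Run the minimal model program over $Y$ \cite{BCHM}. Each step contracts only curves in the transform of $E$, so it is an isomorphism on $T^*U$. The program ends with a terminalization $\Y$, and $T^*U\subset\Y^\reg$.

Restrict $\O_\hbar$ to $T^*U$ and push forward to $U$. Take the vectors that are finite for the scaling of the fibers, and set $\hbar=1$. The result is a sheaf of filtered algebras $\mathcal D'$ with $\gr\mathcal D'=\operatorname{Sym}T_U$, that is, a sheaf of twisted differential operators.

Such sheaves are classified by the vector space $\mathbb H^2(U,\Omega^{\ge1})$. Passing to the opposite algebra sends a class $\gamma$ to $c_1(\omega_U)-\gamma$ \cite[\S2]{BB}. Since $\O_\hbar$ is even, $\mathcal D'$ is isomorphic to its opposite. So its class is $\frac12c_1(\omega_U)$.

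Restriction of sections now gives the homomorphism $\A\to\Gamma(U,\mathcal D')=D(X,\omega^{1/2})$. The part of $\A_\hbar$ of fiber degree zero is the corresponding part of $\CC[Y]$. It contains $R$, which maps identically to $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Let $J$ be a non-zero ideal of $D(X,\omega^{1/2})$. Taking repeated commutators with elements of $R$, we find a non-zero element of $J\cap R$. By Proposition \ref{embed}, the inverse image of $J$ in $\A$ is a non-zero ideal. By Theorem \ref{main}, it contains $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Suppose first that $k=\CC$. If the graded ring $R$ is $\QQ$-Gorenstein, then some power of $\omega_U$ is trivial. So $c_1(\omega_U)=0$ in $\mathbb H^2(U,\Omega^{\ge1})$, and $D(R)\cong D(X,\omega^{1/2})$ is simple.

If the identity component $G^\circ$ is semisimple, then $\CC[W]^{G^\circ}$ is factorial and finite over $R$. The class group of $R$ is then torsion, so $R$ is $\QQ$-Gorenstein.

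For general $k$, descend $G$ and $W$ to a finitely generated subfield $k_0$, and embed $k_0$ in $\CC$. Forming invariants and forming differential operators both commute with field extension. Hence the ring of differential operators over $k_0$ is simple. Its center is $k_0$, so it remains simple after extending scalars to $k$.
\end{proof}

\subsection{Questions}\label{ss52}
When $R$ is not $\QQ$-Gorenstein, $D(R)$ and $D(X,\omega^{1/2})$ correspond to different twists. Our argument applies only to the second, because it needs the period to vanish in Proposition \ref{weight}. We make no claim about $D(R)$ in that case.

In the proof of Theorem \ref{main}, the group is used only to supply conical slices and the alternative in Lemma \ref{dichotomy}. This suggests two problems.

\begin{questions}
Does Theorem \ref{thC} hold for symplectic representations that are not of cotangent type?
\end{questions}

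\begin{questions}
Let $R$ be a normal $\QQ$-Gorenstein affine domain of characteristic zero that is simple as a $D(R)$-module. Is $D(R)$ a simple ring?
\end{questions}

\end{document}
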